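\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}{Example}
\newcommand{\M}{\mathcal M}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathrm E}
\newcommand{\LL}{\mathrm L}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\iM}[1]{\int_{\M}{#1}\,d\mu}

\title{Yamabe metrics, Ricci flow and Berger spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Berger metric on an odd-dimensional sphere, and every left-invariant metric on the three-sphere, minimizes the Yamabe functional in its conformal class. The minimizer is unique up to scaling unless the metric is round. This determines the Yamabe constants of these metrics. Both statements follow from a general principle: along a Ricci flow whose scalar curvature depends only on time, the minimizing property propagates backwards. The proof rests on a weighted Bochner identity in which the Ricci term is kept in integral form. We also characterize the compact homogeneous spaces on which all invariant metrics are minimizers, treat the canonical variation of Einstein submersions, and obtain a remainder term in the sharp Sobolev inequality on Sasaki-Einstein manifolds.
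\end{abstract}

\maketitle

Throughout, $(\M,g)$ is a closed connected Riemannian manifold of dimension $d\ge3$, with volume $V$ and \emph{constant} scalar curvature $S$. Integrals and $L^q$ norms refer to the Riemannian measure divided by $V$, denoted by $\mu$. We set $p:=2d/(d-2)$ and write
\[
\LL v:=\nabla^2v-\frac{\Delta v}d\,g\,,\qquad\E:=\Ric-\frac Sd\,g
\]
for the trace free parts of the Hessian and of the Ricci tensor. The inner product of two tensors is $\mathrm A:\mathrm B$, and $\|\mathrm A\|^2:=\mathrm A:\mathrm A$. The Yamabe constant of the conformal class of $g$ is
\begin{equation}\label{Y}
Y(g):=V^{2/d}\inf_{u\in H^1(\M)\setminus\{0\}}\frac{\frac{4(d-1)}{d-2}\,\|\nabla u\|_2^2+S\,\|u\|_2^2}{\|u\|_p^2}\,.
\end{equation}
One says that $g$ is a \emph{Yamabe metric} if the constants achieve this infimum, that is, if $Y(g)=S\,V^{2/d}$. We call it \emph{strict} if there is no other minimizer. Metrics with $S\le0$ are strict Yamabe metrics. So are Einstein metrics other than round spheres, by Obata's theorem~\cite{Ob}.

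Homogeneous metrics are the simplest other candidates, and we ask which of them are Yamabe metrics. Our main tool is the following result.

\begin{Thm}\label{Thm:Main}
Let $(g(t))_{0\le t<T}$ solve $\partial_tg=-2\,\Ric$ on $\M$, with a scalar curvature that depends only on $t$. Assume one of the following conditions:
\begin{enumerate}
\item[(i)] $g(t_1)$ is a Yamabe metric for some $t_1\in(0,T)$;
\item[(ii)] $S>0$ near $T$ and $\liminf_{t\to T}\|\E\|/S=0$, in which case we set $t_1:=T$.
\end{enumerate}
Then $g(t)$ is a Yamabe metric for every $t\in[0,t_1)$, and it is strict unless it is a round sphere.
\end{Thm}

For such a flow, the equation $\partial_tS=\Delta S+2\,\|\Ric\|^2$ shows that $\|\E\|$ also depends only on $t$, so that (ii) makes sense. No sign is required of the Ricci curvature of $g(0)$.

\begin{Cor}\label{Cor:Hom}
Let a compact Lie group $G$ act transitively on $\M$. All $G$-invariant metrics are Yamabe metrics if and only if $S\,V^{2/d}$ is bounded from above on the set of $G$-invariant metrics. In that case all of them are strict, except round spheres.
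\end{Cor}

The \emph{Berger metrics} on $\Sph^{2n+1}$ are $g_s:=g_1+(s-1)\,\eta\otimes\eta$ with $s>0$, where $g_1$ is the unit round metric and $\eta$ is dual to the unit Hopf field. Up to an automorphism, a left-invariant metric on $\Sph^3=\mathrm{SU}(2)$ has the form $g_{a,b,c}=a\,\sigma_1^2+b\,\sigma_2^2+c\,\sigma_3^2$, where $(\sigma_i)$ is a left-invariant coframe which is orthonormal for $g_1$.

\begin{Cor}\label{Cor:Berger}
All the metrics $g_s$ and $g_{a,b,c}$ are Yamabe metrics, and they are strict unless they are round. With $d=2n+1$,
\begin{gather*}
Y(g_s)=(d-1)\,(d+1-s)\,s^{1/d}\,|\Sph^d|^{2/d}\,,\\
Y(g_{a,b,c})=2\,(2\pi^2)^{2/3}\,\frac{2\,(ab+bc+ca)-a^2-b^2-c^2}{(abc)^{2/3}}\,.
\end{gather*}
\end{Cor}

Let us describe what was known. A metric of constant positive scalar curvature need not be a Yamabe metric. Products with one large factor violate Aubin's bound $Y(g)\le Y(\Sph^d)$: see~\cite{Sch,AFP}. In the other direction, Kato~\cite{Ka} gave a comparison criterion which covers the Berger metrics with $s\ge d$. Their scalar curvature is positive exactly for $s<d+1$, so this leaves out most of the relevant range. B\"ohm, Wang and Ziller~\cite{BWZ} showed that metrics of constant scalar curvature which are close to an Einstein metric are Yamabe metrics, and de Lima, Piccione and Zedda~\cite{LPZ} added uniqueness. These two results rely on compactness and exclude the round sphere.

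For homogeneous spheres, the local theory is well understood. Bettiol and Piccione~\cite{BP} proved that non-round Berger metrics are locally rigid solutions of the Yamabe problem. They also found bifurcations for the quaternionic and octonionic Hopf fibrations. Lauret~\cite{La} obtained local rigidity for all non-round $g_{a,b,c}$, and Bettiol, Lauret and Piccione~\cite{BLP} determined the stable homogeneous metrics on all compact rank one symmetric spaces. These works are based on the spectrum of the Laplacian and do not give global minimality. To our knowledge, minimality was open even for Berger metrics arbitrarily close to the round one.

The difficulty near $s=1$ is visible in the spectrum. There the first positive eigenvalue of $-\Delta$ is $\lambda_1=2n+1/s$, and minimality requires that
\[
\lambda_1-\frac S{d-1}=\frac{(s-1)^2}s
\]
be nonnegative. Lower bounds for $Y$ based on the smallest eigenvalue of the Ricci tensor lose a term of order $|s-1|$, so they cannot succeed.

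Our method comes from the work of Dolbeault, Esteban and Jankowiak~\cite{DEJ} on Onofri inequalities on surfaces. They integrate the Bochner formula against a weight determined by the solution and complete a square involving the trace free Hessian. The Ricci term stays under the integral, which gives a non-local criterion, and the same computation makes a functional monotone along a flow. We follow this scheme with the weight used by Obata~\cite{Ob} and by Bidaut-V\'eron and V\'eron~\cite{BVV}, and with two changes. The square is completed with the trace free Ricci tensor, in a way which shifts the weight by one power of the solution. The flow then acts on the metric instead of the function. The derivative of the Yamabe constant along the Ricci flow was computed by Chang and Lu~\cite{CL}. What is new here is the estimate of Proposition~\ref{Prop:Estimate}, which gives a sign to the derivative of the ratio $Y/(S\,V^{2/d})$.

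Theorem~\ref{Thm:Main} is proved in Section~\ref{Sec:Main} for $d\ge4$ and in Section~\ref{Sec:d=3} for $d=3$. The two corollaries are proved in Section~\ref{Sec:Cor}. Section~\ref{Sec:Sub} deals with metrics which need not be homogeneous, and with an improved Sobolev inequality. All our results concern minimizers: we do not exclude other conformal metrics of constant scalar curvature with higher energy.

\section{Proof of Theorem~\ref{Thm:Main} when $d\ge4$}\label{Sec:Main}

We first work with a fixed metric such that $S>0$, and set $\mathsf e:=\max_\M\|\E\|$. Everything up to~\eqref{Moments} is valid for any $d\ge3$.

\subsection*{Preliminaries}
Define
\[
\mathcal F_g[u]:=\frac{\|u\|_2^2+\frac{4(d-1)}{d-2}\,\frac{\|\nabla u\|_2^2}S}{\|u\|_p^2}\,,\qquad\rho(g):=\inf\mathcal F_g=\frac{Y(g)}{S\,V^{2/d}}\in(0,1]\,.
\]
Thus $g$ is a Yamabe metric if and only if $\rho(g)=1$. Let $\Lambda(g)$ be the largest constant such that
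\begin{equation}\label{Sobolev}
\|\nabla u\|_2^2\ge\frac\Lambda{p-2}\,\big(\|u\|_p^2-\|u\|_2^2\big)\quad\forall\,u\in H^1(\M)\,.
\end{equation}
The condition $\rho=1$ is equivalent to $\Lambda\ge S/(d-1)$. Since $\|u\|_2\le\|u\|_p$, we also have $\rho\ge\min\{1,(d-1)\,\Lambda/S\}$. A theorem of Ilias~\cite{Il} (see also~\cite{BVV}) states that $\Lambda\ge d\,\kappa/(d-1)$ if $\Ric\ge\kappa\,g$ with $\kappa>0$. Taking $\kappa=S/d-\mathsf e$, we obtain
\begin{equation}\label{Ilias}
\frac{(d-1)\,\Lambda}S\ge1-\frac{d\,\mathsf e}S\quad\mbox{and}\quad\rho\ge1-\frac{d\,\mathsf e}S\,.
\end{equation}
Both bounds are trivial if $\kappa\le0$.

By the solution of the Yamabe problem (see~\cite{LP}), $\mathcal F_g$ has a minimizer. Any minimizer is a constant multiple of a smooth positive solution of
\begin{equation}\label{EL}
-\,\frac{4\,(d-1)}{d-2}\,\Delta u+S\,u=S\,u^{p-1}\,.
\end{equation}
Let $u$ be any smooth positive solution of~\eqref{EL}. The estimate we are looking for is invariant under scaling of $g$, so we assume that $S=d\,(d-1)$. Then $v:=u^{-2/(d-2)}$ solves
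\begin{equation}\label{ELv}
2\,v\,\Delta v=d\,\big(|\nabla v|^2+1-v^2\big)\,.
\end{equation}
We also record that
\begin{equation}\label{uv}
\nabla u\otimes\nabla u=\tfrac14\,(d-2)^2\,v^{-d}\,\nabla v\otimes\nabla v\,.
\end{equation}

\subsection*{A weighted Bochner identity}
Differentiating~\eqref{ELv} gives
\[
v\,\nabla\Delta v=d\,\LL v\,(\nabla v)-d\,v\,\nabla v\,.
\]
The Bochner formula, in the form $\operatorname{div}\LL v=\frac{d-1}d\,\nabla\Delta v+\Ric\,(\nabla v)$, then yields
\[
\operatorname{div}\big(v^{1-d}\,\LL v\big)=v^{1-d}\,\E\,(\nabla v)\,.
\]
We take the inner product with $\nabla v$ and integrate by parts, to get
\begin{equation}\label{Bochner}
\iM{\Big[\,\|\LL v\|^2+\E(\nabla v,\nabla v)\Big]\,v^{1-d}}=0\,.
\end{equation}
If $\E=0$, this is Obata's identity. In general it controls the Ricci term with the weight $v^{1-d}$. In view of~\eqref{uv}, we need the weight $v^{-d}$.

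\subsection*{A change of weight based on the Bianchi identity}
Since $S$ is constant, $\E$ is divergence free. It is also trace free, so that
\[
\iM{v^j\,\E:\LL v}=-\,j\iM{v^{j-1}\,\E(\nabla v,\nabla v)}\quad\forall\,j\in\mathbb R\,.
\]
With $j=2-d$, this turns~\eqref{Bochner} into
\[
\iM{\Big[\,\|\LL v\|^2+\frac v{d-2}\,\E:\LL v\Big]\,v^{1-d}}=0\,.
\]
With $j=1-d$, it gives, for any constant $c>0$,
\[
c\,\frac{d-1}{d-2}\iM{v^{-d}\,\E(\nabla v,\nabla v)}=\iM{\frac c{d-2}\,(\E:\LL v)\,v^{1-d}}\,.
\]
We subtract the first identity from the second and complete the square:
\begin{multline*}
c\,\frac{d-1}{d-2}\iM{v^{-d}\,\E(\nabla v,\nabla v)}+\iM{\Big\|\,\LL v+\frac{v-c}{2\,(d-2)}\,\E\,\Big\|^2\,v^{1-d}}\\
=\frac1{4\,(d-2)^2}\iM{(v-c)^2\,\|\E\|^2\,v^{1-d}}\,.
\end{multline*}
In particular,
\begin{equation}\label{Shift}
\iM{v^{-d}\,\E(\nabla v,\nabla v)}\le\frac{\mathsf e^2}{4\,(d-1)\,(d-2)\,c}\iM{(v-c)^2\,v^{1-d}}\,.
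\end{equation}
The left-hand side is linear in $\E$, while the right-hand side is quadratic. This is the gain of one order that Berger spheres require.

\subsection*{Moments of the solution}
Let
\[
I_j:=\iM{v^{j-d}}\,,\qquad J_j:=\iM{v^{j-d}\,|\nabla v|^2}\,.
\]
Multiplying~\eqref{ELv} by $v^{j-d}$ and integrating by parts, we find that
\begin{equation}\label{Moments}
(d-2-2j)\,J_j=d\,(I_j-I_{j+2})\,.
\end{equation}
Assume now that $d\ge4$. Then~\eqref{Moments} with $j=1$ shows that $I_3\le I_1$. We also have $2\,I_1\le I_0+I_2$, because $2\,v\le1+v^2$. Using~\eqref{Moments} with $j=0$ in the last step, we get
\[
\iM{(v-1)^2\,v^{1-d}}=I_3-2\,I_2+I_1\le2\,(I_1-I_2)\le I_0-I_2=\frac{d-2}d\,J_0\,.
\]
Inserting this in~\eqref{Shift} with $c=1$ and recalling~\eqref{uv}, we arrive at the following estimate.

\begin{Prop}\label{Prop:Estimate}
If $d\ge4$ and $S>0$, every smooth positive solution of~\eqref{EL} satisfies
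\[
\iM{\E(\nabla u,\nabla u)}\le\frac{\mathsf e^2}{4\,S}\,\|\nabla u\|_2^2\,.
\]
\end{Prop}

Only the weaker bound
\begin{equation}\label{Key}
\iM{\E(\nabla u,\nabla u)}\le\frac{3\,\mathsf e^2}{4\,S}\,\|\nabla u\|_2^2
\end{equation}
is used below.

\subsection*{Monotonicity along the flow}
Let $g(t)$ be as in Theorem~\ref{Thm:Main}. Since $S'=2\,\|\Ric\|^2\ge0$, the times at which $S>0$ form an interval ending at $T$, if there are any. At the other times there is nothing to prove, so we work on this interval.

The volume element evolves by $\partial_t\,dv_g=-S\,dv_g$, and $S$ depends only on $t$. Hence $\mu$ does not depend on $t$, and neither do $\|u\|_2$ and $\|u\|_p$ for a fixed function $u$. Using $\partial_t|\nabla u|^2=2\,\Ric(\nabla u,\nabla u)$ and $\|\Ric\|^2=S^2/d+\|\E\|^2$, we obtain
\begin{equation}\label{Derivative}
\frac d{dt}\,\frac{\|\nabla u\|_2^2}S=\frac2S\left[\iM{\E(\nabla u,\nabla u)}-\frac{\|\E\|^2}S\,\|\nabla u\|_2^2\right].
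\end{equation}
This shows that the ratio $\|\nabla u\|_2^2/S$ changes at a locally bounded relative rate, uniformly in $u$. Therefore $\rho(t):=\rho(g(t))$ and $\Lambda/S$ are continuous functions of $t$.

Fix a time $t_0$ and let $u$ minimize $\mathcal F_{g(t_0)}$. By~\eqref{Key} and~\eqref{Derivative},
\begin{equation}\label{Decay}
\frac d{dt}\,\mathcal F_{g(t)}[u]\Big|_{t=t_0}\le-\,\frac{2\,(d-1)}{d-2}\,\frac{\|\E\|^2}{S^2}\,\frac{\|\nabla u\|_2^2}{\|u\|_p^2}\le0\,.
\end{equation}
We have $\rho(t)\le\mathcal F_{g(t)}[u]$, with equality at $t_0$. So the upper right Dini derivative of $\rho$ is nonpositive at every time. Being continuous, \emph{$\rho$ is nonincreasing.}

\subsection*{Conclusion}
In case (i) we have $\rho(t_1)=1$. In case (ii), \eqref{Ilias} gives $\limsup_{t\to T}\rho(t)=1$. Since $\rho\le1$ and $\rho$ is nonincreasing, $\rho(t)=1$ for all $t<t_1$.

Suppose that $\mathcal F_{g(t_0)}$ has a nonconstant minimizer for some $t_0<t_1$. If $\E\neq0$ at $t_0$, the derivative in~\eqref{Decay} is negative. Then $\rho<1$ just after $t_0$, which is impossible. Hence $g(t_0)$ is Einstein, and it is a round sphere by Obata's theorem. This proves Theorem~\ref{Thm:Main} for $d\ge4$.

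\begin{Rem}
If $\lambda_1$ is the first positive eigenvalue of $-\Delta$, then $\lambda_1\ge S/(d-1)$ for any Yamabe metric, by linearization of~\eqref{Sobolev}. For the non-Einstein metrics $g(t)$, $t<t_1$, of Theorem~\ref{Thm:Main}, the inequality is strict. Indeed, in case of equality an eigenfunction $\varphi$ satisfies $\iM{\E(\nabla\varphi,\nabla\varphi)}=-\iM{\|\LL\varphi\|^2}\le0$ by the Bochner formula. By~\eqref{Derivative}, we would then have $\lambda_1<S/(d-1)$ at slightly later times. This recovers the local rigidity of $g_s$ and $g_{a,b,c}$ proved in~\cite{BP,La}, without computing any spectrum.
\end{Rem}

\section{The case $d=3$}\label{Sec:d=3}

When $d=3$, Identity~\eqref{Moments} gives $I_3\ge I_1$, and the choice $c=1$ is no longer convenient. We optimize in $c$ instead. Here $v=u^{-2}$, so that
\[
I_3=1\,,\qquad I_2=\|u\|_2^2\,,\qquad I_1=\|u\|_4^4\,,\qquad J_0=4\,\|\nabla u\|_2^2\,.
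\]
With $c=I_1^{-1/2}$ we obtain
\[
\frac1c\iM{(v-c)^2\,v^{-2}}=2\,\big(\|u\|_4^2-\|u\|_2^2\big)\,.
\]
The inequalities of H\"older and Young give
\[
\|u\|_4^2\le\|u\|_2^{1/2}\,\|u\|_6^{3/2}\le\tfrac14\,\|u\|_2^2+\tfrac34\,\|u\|_6^2\,.
\]
Together with~\eqref{Sobolev}, this shows that
\[
\frac1c\iM{(v-c)^2\,v^{-2}}\le\frac32\,\big(\|u\|_6^2-\|u\|_2^2\big)\le\frac3{2\,\Lambda}\,J_0\,.
\]
By~\eqref{Shift}, the following counterpart of Proposition~\ref{Prop:Estimate} holds.

\begin{Prop}\label{Prop:d=3}
If $d=3$ and $S>0$, every smooth positive solution of~\eqref{EL} satisfies
\[
\iM{\E(\nabla u,\nabla u)}\le\frac{3\,\mathsf e^2}{16\,\Lambda}\,\|\nabla u\|_2^2\,.
\]
In particular, \eqref{Key} holds if $\Lambda\ge S/4$.
\end{Prop}

Hence~\eqref{Decay} holds, and $\rho$ is nonincreasing, on any time interval where $\Lambda\ge S/4$.

Consider case (i), with $S(t_1)>0$. If $\rho(t_0)=1$, then $\Lambda\ge S/2$ at $t_0$. By continuity $\Lambda\ge S/4$ near $t_0$, and so $\rho=1$ slightly before $t_0$. Since the condition $\rho=1$ is closed, it propagates from $t_1$ to all earlier times at which $S>0$.

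Consider case (ii). We claim that $\|\E\|/S\to0$ as $t\to T$. This follows by continuity if the flow extends smoothly beyond $T$. Otherwise $T$ is the maximal existence time, and (ii) implies that $\Ric>0$ at some time. The claim then follows from Hamilton's theorem~\cite{Ha}, by which the rescaled flow converges to a metric of constant positive curvature. By~\eqref{Ilias}, we have $\Lambda\ge S/4$ near $T$ and $\rho\to1$. Thus $\rho=1$ near $T$, and we are back to case~(i).

Strictness is obtained as in Section~\ref{Sec:Main}, because~\eqref{Decay} is available whenever $\rho=1$. The proof of Theorem~\ref{Thm:Main} is complete.

\section{Proof of Corollaries~\ref{Cor:Hom} and~\ref{Cor:Berger}}\label{Sec:Cor}

Let $g$ be a $G$-invariant metric with $S>0$. Its Ricci flow is $G$-invariant and solves an ordinary differential equation on the cone of invariant metrics. Let $[0,T)$ be the maximal interval of existence. We have $T<\infty$, because $S'\ge2\,S^2/d$.

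Moreover $S\to\infty$ as $t\to T$ (see~\cite{Lf} for a more general statement). Indeed, if $S$ were bounded, then $\|\Ric\|^2=S'/2$ would be integrable on $[0,T)$, and so would $\|\Ric\|$. The metrics $g(t)$ would stay in a compact subset of the cone, and the solution could be continued. Finally,
\begin{equation}\label{Normalized}
\frac d{dt}\log V=-\,S\,,\qquad\frac d{dt}\log\big(S\,V^{2/d}\big)=\frac{2\,\|\E\|^2}S\,.
\end{equation}

Assume that $S\,V^{2/d}$ stays bounded. Then $V\to0$, and~\eqref{Normalized} gives
\[
\int_0^TS\,dt=\infty\,,\qquad\int_0^T\frac{\|\E\|^2}{S^2}\,S\,dt<\infty\,.
\]
Therefore $\liminf_{t\to T}\|\E\|/S=0$, and case (ii) of Theorem~\ref{Thm:Main} applies.

If $S\,V^{2/d}$ is unbounded, it tends to infinity by~\eqref{Normalized}. Aubin's bound $Y(g)\le Y(\Sph^d)$ then shows that $g(t)$ is not a Yamabe metric for $t$ near $T$. With case (i) of Theorem~\ref{Thm:Main} and the continuity of $\rho$, we obtain a dichotomy.

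\begin{Prop}\label{Prop:Dichotomy}
Consider the maximal Ricci flow of a homogeneous metric with $S>0$. If $S\,V^{2/d}$ stays bounded, every $g(t)$ is a Yamabe metric, strict unless it is a round sphere. Otherwise, the set of times at which $g(t)$ is a Yamabe metric is either empty or of the form $[0,t_*]$ with $t_*<T$.
\end{Prop}

Corollary~\ref{Cor:Hom} follows. The boundedness of $S\,V^{2/d}$ is sufficient by Proposition~\ref{Prop:Dichotomy}, and it is necessary by Aubin's bound.

The $\mathrm U(n+1)$-invariant metrics on $\Sph^{2n+1}$ are the multiples of the Berger metrics. For $g_s$ one has
\[
S=(d-1)\,(d+1-s)\,,\qquad V=\sqrt s\,|\Sph^d|\,.
\]
The function $s\mapsto(d+1-s)\,s^{1/d}$ is bounded from above, so Corollary~\ref{Cor:Hom} applies.

For $g_{a,b,c}$, Milnor's formulae~\cite{Mi} give
\[
S=2\,\frac{2\,(ab+bc+ca)-a^2-b^2-c^2}{abc}\,,\qquad V=2\pi^2\sqrt{abc}\,.
\]
With $(x,y,z)=(a^{2/3},b^{2/3},c^{2/3})$, Schur's inequality shows that
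\[
x^3+y^3+z^3+3\,xyz\ge xy\,(x+y)+yz\,(y+z)+zx\,(z+x)\ge2\,(ab+bc+ca)\,.
\]
Hence $S\,V^{2/3}\le6\,(2\pi^2)^{2/3}$, and Corollary~\ref{Cor:Hom} applies with $G=\mathrm{SU}(2)$. In both cases $Y=S\,V^{2/d}$, which proves Corollary~\ref{Cor:Berger}.

\begin{Rem}
Inequality~\eqref{Sobolev} passes to finite Riemannian quotients, since $\mu$ is normalized. Thus the quotients of the above metrics, on lens spaces for instance, are Yamabe metrics too.

Corollary~\ref{Cor:Hom} also applies to $G/H$ whenever $G$ is compact and connected and $H$ is a maximal connected closed subgroup. Indeed, Wang and Ziller~\cite{WZ} proved that the scalar curvature is then bounded from above on the invariant metrics of volume one.
\end{Rem}

\section{Einstein submersions and an improved Sobolev inequality}\label{Sec:Sub}

Theorem~\ref{Thm:Main} does not require any isometry. Let $(\M,g_1)\to B$ be a Riemannian submersion with totally geodesic fibres. Assume that the fibres, the total space and the base are Einstein, with respective constants
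\[
0\le\lambda_F<\lambda<\lambda_B\,.
\]
Let $g_s$ be the \emph{canonical variation}, obtained by multiplying the metric of the fibres by $s>0$. By O'Neill's formulae~\cite[9.70]{Be}, the vertical and horizontal spaces are eigenspaces of the Ricci tensor of $g_s$, with eigenvalues
\[
r_V=\frac{\lambda_F}s+(\lambda-\lambda_F)\,s\,,\qquad r_H=\lambda_B-(\lambda_B-\lambda)\,s\,.
\]
In particular the scalar curvature is constant, and
\[
s\,(r_V-r_H)=(\lambda_B-\lambda_F)\,(s-1)\,(s-s_0)\,,\qquad s_0:=\frac{\lambda_F}{\lambda_B-\lambda_F}\,.
\]
The family $y\,g_s$ solves the Ricci flow if, in the time variable $\tau$ given by $dt=y\,d\tau$,
\[
\frac{ds}{d\tau}=-\,2\,(\lambda_B-\lambda_F)\,(s-1)\,(s-s_0)\,,\qquad\frac d{d\tau}\log y=-\,2\,r_H\,.
\]

If initially $s>\min\{1,s_0\}$, then $s\to\max\{1,s_0\}$ as $\tau\to\infty$. The limit is an Einstein metric of positive scalar curvature, so case (ii) of Theorem~\ref{Thm:Main} applies. If $s=\min\{1,s_0\}>0$, the metric is Einstein.

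If $0<s<\min\{1,s_0\}$, then $s$ decreases through all smaller positive values. By case~(i), the values in this range for which $g_s$ is a Yamabe metric form an interval ending at $\min\{1,s_0\}$, or there are none. Small values are excluded, since $S\,V^{2/d}$ is of order $s^{k/d-1}$ as $s\to0$, where $k<d$ is the dimension of the fibres. Using once more the continuity of $\rho$, we obtain the following result.

\begin{Thm}\label{Thm:Sub}
If $\lambda_F=0$, then $g_s$ is a Yamabe metric for every $s>0$. If $\lambda_F>0$, there is an $s_*\in(0,\min\{1,s_0\}]$ such that $g_s$ is a Yamabe metric if and only if $s\ge s_*$.
\end{Thm}

\begin{Ex}
For the Hopf fibrations
\[
\Sph^{4n+3}\to\mathbb{HP}^n\,,\qquad\mathbb{CP}^{2n+1}\to\mathbb{HP}^n\,,\qquad\Sph^{15}\to\Sph^8\,,
\]
the pair $(\lambda_F,\lambda_B)$ equals $(2,4n+8)$, $(4,4n+8)$ and $(6,28)$ respectively. Hence $g_s$ is a Yamabe metric for all $s\ge\frac1{2n+3}$, $s\ge\frac1{n+1}$ and $s\ge\frac3{11}$ respectively. This covers the whole range starting at the second homogeneous Einstein metric. Our method does not give the exact value of $s_*$.
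\end{Ex}

\begin{Ex}\label{Ex:Sasaki}
Let $(\M,g_1)$ be a Sasaki-Einstein manifold of dimension $d=2n+1$, with Reeb field $\xi$ and contact form $\eta$. Locally, the Reeb foliation is a submersion as above, with $(\lambda_F,\lambda,\lambda_B)=(0,2n,2n+2)$. O'Neill's formulae are local, so the proof of Theorem~\ref{Thm:Sub} applies even if the orbits of $\xi$ are not closed. Thus $g_s=g_1+(s-1)\,\eta\otimes\eta$ is a Yamabe metric for every $s>0$, and its scalar curvature is $(d-1)\,(d+1-s)$.
\end{Ex}

\begin{Ex}
The metrics of Example~\ref{Ex:Sasaki} all have the same measure $\mu$. Let
\[
\mathcal D[u]:=\frac{\|u\|_p^2-\|u\|_2^2}{p-2}\,.
\]
Written with the gradient of $g_1$, Inequality~\eqref{Sobolev} for $g_s$ gives
\[
\|\nabla u\|_2^2+\Big(\frac1s-1\Big)\,\|\xi u\|_2^2\ge(d+1-s)\,\mathcal D[u]\quad\forall\,s>0\,.
\]
This is trivial for $s\ge d+1$. Optimizing in $s$, we find that on any Sasaki-Einstein manifold
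\[
\|\nabla u\|_2^2-d\,\mathcal D[u]\ge\Big(\|\xi u\|_2-\sqrt{\mathcal D[u]}\,\Big)^2\quad\forall\,u\in H^1(\M)\,.
\]
On $\Sph^{2n+1}$, the left-hand side is the deficit in the sharp Sobolev inequality. The constant $1$ in front of the remainder term is optimal there. To see this, take $u=\mathrm{Re}\,z_1^k$ on $\Sph^{2n+1}\subset\mathbb C^{n+1}$. Then
\[
\|\xi u\|_2^2=k^2\,\|u\|_2^2\,,\qquad\|\nabla u\|_2^2=k\,(k+2n)\,\|u\|_2^2\,,\qquad\mathcal D[u]=O\big(k^{2n/d}\big)\,\|u\|_2^2\,,
\]
so the ratio of the two sides tends to $1$ as $k\to\infty$.
\end{Ex}

\end{document}
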